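\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{a4wide}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\NN{{\mathcal N}}
\def\VV{{\mathcal V}}
\def\OO{{\mathcal O}}
\DeclareMathOperator{\Int}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Analytic Kupka--Smale maps without sinks or sources]{Real analytic Kupka--Smale diffeomorphisms of the sphere with neither sinks nor sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a real analytic Kupka--Smale diffeomorphism of the two-sphere with neither sinks nor sources. This settles the case left open by the $C^1$, $C^2$ and $C^\infty$ examples of Bowen--Franks, Franks--Young and Gambaudo--van Strien--Tresser. The example has zero entropy, and its periodic orbits form two period doubling cascades. On any closed surface, analytic Kupka--Smale diffeomorphisms with neither sinks nor sources are uniformly dense among homeomorphisms. We also show that they are not negligible in the sense of measure: in suitable analytic one-parameter families they occupy a proportion of the parameters arbitrarily close to one.
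\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism of a closed surface is Kupka--Smale when its periodic orbits are hyperbolic and their stable and unstable manifolds meet transversally. On the sphere $S^2$ every Axiom A diffeomorphism has a periodic sink or source \cite{Pl}, and Smale asked whether the Kupka--Smale property is enough to force one. In 1976 Bowen and Franks \cite{BF} answered with a $C^1$ counterexample. The regularity was raised to $C^2$ by Franks and Young \cite{FY}, and to $C^\infty$ by Gambaudo, van Strien and Tresser \cite{GST} in 1989. The real analytic case remained open. The question is recalled by Moreira \cite{Mo}, who proves that, under a bounded geometry assumption, the cascades of the first two examples cannot occur for area contracting $C^\infty$ maps.

The example of \cite{GST}, which we call the GST model, is assembled from an analytic infinitely renormalizable embedding of the disk and its inverse. Bump functions are used to join the two hemispheres and to obtain transversality. One cannot simply approximate the result by an analytic map, because a small perturbation may end the cascade with a sink.

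Our main result (Theorem \ref{sphere}) is that an analytic example exists, with zero entropy. The construction works on every closed surface, uniformly close to any given homeomorphism (Theorem \ref{general} and Corollary \ref{dense}). We also answer the measure-theoretic form of Smale's question in the negative (Theorem \ref{measure}): there is an open set of one-parameter families in which most parameters give neither sinks nor sources, and for a dense set of analytic families in it almost all of these parameters give Kupka--Smale maps.

The proof rests on a localization. The survival of the cascades is guaranteed by finitely many equations, and the differentials of these equations see a perturbation only in an arbitrarily small complex neighbourhood of the limit Cantor sets. A smooth map that is analytic near these sets can be approximated by polynomials in such a neighbourhood. So any bump function placed away from the Cantor sets can be replaced by a polynomial, at an arbitrarily small cost in the equations. Finitely many further polynomials then correct the error.

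Several ingredients are borrowed. The planar renormalization operator and its degenerate fixed point are due to Collet, Eckmann and Koch \cite{CEK}, and the idea of finding embeddings on its stable manifold is that of \cite{GST}. The description of the Cantor set by contractions follows de Carvalho, Lyubich and Martens \cite{CLM}. Heteroclinic tangencies and the Kupka--Smale property for the resulting analytic maps of one disk are studied by Lyubich and Martens \cite{LM}. Gaussian smoothing goes back to Whitney \cite{Wh}, and Broer and Tangerman \cite{BT} used it to prove Kupka--Smale theorems in the analytic class. Our transversality argument is phrased in the spirit of prevalence \cite{HSY}. Theorem \ref{measure} relies on Berger's version \cite{Be1,Be2} of the Benedicks--Carleson theorem \cite{BC}; the other results do not.

Section 2 prepares the local models. Subsections 2.1 and 2.2 treat period doubling, subsection 2.3 treats H\'enon-like maps, and subsection 2.4 glues these models into a surface. The results are stated in section 3. After two general tools in subsections 3.1 and 3.2, the reduction to finitely many equations is made in subsection 3.3, and the proofs are completed in subsections 3.4 and 3.5.

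\section{Cascades of periodic orbits}

Sinks, sources and saddles are always hyperbolic periodic orbits. A \emph{disk} is a closed disk with $C^\infty$ boundary. A holomorphic or polynomial map is \emph{real} if it commutes with complex conjugation, and all our polynomial maps are real.

\subsection{Infinitely renormalizable maps}

We start from the Feigenbaum--Coullet--Tresser fixed point. We need only its existence, and not the hyperbolicity of renormalization.

\begin{proposition}[Lanford \cite{La}; see also \cite{CE}]\label{feig}
There is an even real analytic map $\phi:[-1,1]\to[-1,1]$ with the following properties.
\begin{enumerate}
\item $\phi(0)=1$, $\phi''(0)<0$, and $\phi'<0$ on $(0,1]$.
\item The Schwarzian derivative of $\phi$ is negative on $(0,1]$.
\item With $\lambda=\phi(1)$, $a=-\lambda$ and $b=\phi(a)$, we have $0<a<b<1$ and
$$\phi(\phi(\lambda x))=\lambda\phi(x).$$
\end{enumerate}
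\end{proposition}

In particular $\phi(b)=a^2$. Thus $\phi$ maps $[-a,a]$ onto $[b,1]$, and $[b,1]$ onto $[-a,a^2]$.

\begin{lemma}\label{oned}
We have $a|\phi'|<1$ on $[-a,a]$. There is a fixed point $p\in(a,b)$ with $\phi'(p)<-1$, and no other point has its whole forward orbit in $[a,b]$.
\end{lemma}

\begin{proof}
We use the minimum principle: if $g$ has negative Schwarzian derivative and no critical point on an interval, then $|g'|$ has no interior local minimum.

Differentiating the functional equation gives $\phi'(\phi(\lambda x))\phi'(\lambda x)=\phi'(x)$. Letting $x\to0$ we get $|\phi'(1)|=1/a$, and then $x=1$ gives $|\phi'(a)\phi'(b)|=1/a$. If $|\phi'(x_0)|\geq1/a$ for some $x_0\in(0,a]$, then $|\phi'|\geq1/a$ on $[x_0,1]$. This gives $1/a\geq1/a^2$, which is false.

Since $\phi(a)>a$ and $\phi(b)<b$, there is a fixed point $p\in(a,b)$. On $[a,b]$ the map $\phi^2$ is increasing and has negative Schwarzian derivative and no critical point. Moreover $\phi^2(a)=a^2<a$ and $\phi^2(b)=\phi(a^2)>b$. By the mean value theorem, on each side of any fixed point of $\phi^2$ in $[a,b]$ there is a point where $(\phi^2)'>1$. So $(\phi^2)'>1$ at every such fixed point, and $p$ is the only one. Hence $\phi^2$ moves every other point of $[a,b]$ away from $p$ until it leaves $[a,b]$.
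\end{proof}

Write $\phi(x)=r(x^2)$. Since $r'<0$ on $[0,1]$, the function $r$ is holomorphic and univalent on a convex open neighbourhood $O$ of $[0,1]$ in $\C$, symmetric about $\R$. For $\alpha>0$ put
$$\psi(x,y)=r(x^2-\alpha y),\qquad \Psi=(\psi,0),\qquad \Lambda(x,y)=(\lambda x,\lambda^2y).$$
Let $S=[-1,1]\times\{0\}$. Let $\Omega$ be the open $\rho$-neighbourhood of $S$ in $\C^2$, and let $B_s$ be the closed $s$-neighbourhood of $S$ in $\R^2$. Fix $\kappa\in(a,1)$ with $a|\phi'|<\kappa$ on $[-a,a]$. Choosing first $\alpha$ and then $\rho$ small, we arrange the following.
\begin{enumerate}
\item[(i)] On $\overline\Omega$ we have $x^2-\alpha y\in O$, $\|D\Lambda\|<\kappa$ and $\|D(\Psi\Lambda)\|<\kappa$.
\item[(ii)] $\Psi(B_{\rho/2})\subset B_{\kappa\rho/2}$, and $\psi>-1$ on $B_\rho$.
\item[(iii)] $\Lambda(B_\rho)$ and $\Psi\Lambda(B_\rho)$ are disjoint.
\end{enumerate}
For (ii), note that $\lambda-Cs\leq\psi\leq1+C\alpha s$ on $B_s$, with $C$ independent of $\alpha\leq1$ and of small $s$. Since $\Lambda$ and $\Psi\Lambda$ map $S$ into itself, (i) shows that they map $\overline\Omega$ into $\Omega$ and $B_{\rho/2}$ into $B_{\kappa\rho/2}$. Fix a convex disk $D$ with $B_{\kappa\rho/2}\subset\Int D$ and $D\subset B_{\rho/2}$. The three maps $\Psi$, $\Lambda$, $\Psi\Lambda$ send $D$ into its interior.

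The \emph{renormalization operator} is
$$\NN(G)=\Lambda^{-1}\circ G^2\circ\Lambda .$$
The functional equation gives $\NN(\Psi)=\Psi$.

\begin{lemma}\label{onestep}
There is an open neighbourhood $\VV$ of $\Psi$ in $C^1(D,\R^2)$ such that every $G\in\VV$ satisfies:
\begin{enumerate}
\item $G(D)\subset\Int D$, $G(\Lambda D)\cap\Lambda D=\emptyset$, $G^2(\Lambda D)\subset\Int\Lambda D$, and $\|D(G\Lambda)\|<\kappa$ on $D$.
\item $G$ has a fixed point $p_G$ with one eigenvalue less than $-1$ and one of modulus less than $1$. It is the only bi-infinite orbit contained in $D\setminus\Int\Lambda D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions in (1) are open and hold for $\Psi$. A bi-infinite orbit of $\Psi$ in $D$ lies on the $x$-axis, where $-1<\psi\leq1$. So it is an orbit of $\phi$ in $\phi([-1,1])=[-a,1]$. If it avoids $\Int\Lambda D$, it avoids $[-a,a]$, hence also $[b,1]$, and it equals $(p,0)$ by Lemma \ref{oned}.

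By compactness, for $G$ close to $\Psi$ all bi-infinite orbits in $D\setminus\Int\Lambda D$ lie in any prescribed neighbourhood of $(p,0)$. The eigenvalues of $D\Psi$ at this point are $\phi'(p)$ and $0$, so it is a hyperbolic fixed point. Hence it has a neighbourhood in which its continuation $p_G$ is the only bi-infinite orbit, for all $G$ that are $C^1$-close to $\Psi$.
\end{proof}

We call $G:D\to\R^2$ a \emph{doubling map} if it is an embedding and $G_n=\NN^n(G)$ belongs to $\VV$ for every $n\geq0$. If $0\leq j<2^n$ has binary expansion $j=\sum e_i2^i$, induction on $n$ gives
\begin{equation}\label{atoms}
G^j\Lambda^n=(G_0^{e_0}\Lambda)\circ(G_1^{e_1}\Lambda)\circ\cdots\circ(G_{n-1}^{e_{n-1}}\Lambda),
\qquad G^{2^n}\Lambda^n=\Lambda^nG_n .
\end{equation}
The sets $G^j(\Lambda^nD)$, $0\leq j<2^n$, are the \emph{atoms of generation $n$}. Put
$$K_G=\bigcap_{n\geq0}\ \bigcup_{0\leq j<2^n}G^j(\Lambda^nD).$$
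Note that $0\in K_G$.

\begin{lemma}\label{cascade}
A doubling map $G$ has exactly one periodic orbit of period $2^n$ for each $n\geq0$, and no other periodic orbit. All these orbits are saddles. The set $K_G$ is a Cantor set on which $G$ is conjugate to the dyadic adding machine. Every ergodic invariant probability measure is carried by $K_G$ or by a periodic orbit.
\end{lemma}

\begin{proof}
By (\ref{atoms}) and Lemma \ref{onestep}, the atoms of generation $n$ are disjoint, are cyclically mapped into one another, and have diameter at most $\kappa^n\operatorname{diam}D$. Each contains two atoms of the next generation. This proves the statement on $K_G$. The point $\Lambda^n(p_{G_n})$ is a saddle of period $2^n$.

Let $\nu$ be an ergodic measure other than the Dirac mass at $p_G$. By Lemma \ref{onestep}, $\nu(\Lambda D)>0$. So $\nu$ is carried by the forward invariant set $\Lambda D\cup G(\Lambda D)$, and its normalized restriction to $\Lambda D$ corresponds under $\Lambda$ to an ergodic measure of $G_1$. Repeating the argument, either $\nu$ is carried by the orbit of some $\Lambda^n(p_{G_n})$, or it is carried by $K_G$. This applies in particular to periodic orbits.
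\end{proof}

\subsection{The GST model}

Let $H$ be the real Banach space of real maps $\overline\Omega\to\C^2$ that are continuous, and holomorphic in $\Omega$, with the uniform norm. Polynomial maps are dense in $H$ because $\Omega$ is convex. For $G$ near $\Psi$ the sets $\Lambda(\overline\Omega)$ and $G\Lambda(\overline\Omega)$ lie in a fixed compact subset of $\Omega$. Hence $\NN$ is an analytic map from a neighbourhood of $\Psi$ in $H$ to $H$, with
\begin{equation}\label{DN}
D\NN(G)V=\Lambda^{-1}\big(V\circ G\Lambda+(DG\circ G\Lambda)\cdot(V\circ\Lambda)\big).
\end{equation}
By Montel's theorem $D\NN(\Psi)$ is compact. So there is an invariant splitting $H=E^s\oplus E^u$, with projections $\pi^s$ and $\pi^u$, such that the spectral radius on $E^s$ is less than $1$, and $E^u$ is finite dimensional with all eigenvalues of modulus at least $1$.

We apply the strong stable manifold theorem \cite[\S5]{HPS}, which requires neither invertibility nor hyperbolicity. It gives a $C^\infty$ map $\gamma$ from an open neighbourhood of $0$ in $E^s$ to $E^u$, with $\gamma(0)=0$ and $D\gamma(0)=0$, such that $W=\Psi+\operatorname{graph}\gamma$ satisfies $\NN(W)\subset W$. The neighbourhood can be taken arbitrarily small. We have $W=\Phi^{-1}(0)$ for the submersion
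$$\Phi(G)=\pi^u(G-\Psi)-\gamma\big(\pi^s(G-\Psi)\big),$$
which is defined on an open subset of $H$ and takes values in $E^u$.

Since $\Phi\circ\NN$ vanishes on $W$, for $G\in W$ there is a linear map $A(G)$ of $E^u$ with
\begin{equation}\label{quot}
D\Phi(\NN G)\,D\NN(G)=A(G)\,D\Phi(G).
\end{equation}
It depends continuously on $G$, and $A(\Psi)=D\NN(\Psi)|_{E^u}$ is invertible. We take $W$ so small that for every $G\in W$:
\begin{enumerate}
\item[(iv)] $A(G)$ is invertible and $G|_D\in\VV$;
\item[(v)] $G\Lambda$ is a $\kappa$-contraction of $\overline\Omega$ into $\Omega$.
\end{enumerate}
Thus every $G\in W$ that embeds $D$ is a doubling map.

\begin{lemma}\label{embed}
The manifold $W$ contains maps that embed a neighbourhood of $D$ in $\R^2$, both preserving and reversing orientation.
\end{lemma}

\begin{proof}
Polynomials are dense in $H$ and $D\NN(\Psi)$ is invertible on $E^u$. So there are polynomial maps $V_1,\dots,V_k$ such that the vectors $\pi^uD\NN(\Psi)V_i$ form a basis of $E^u$. The second row of $D\Psi$ vanishes, so (\ref{DN}) gives
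$$D\NN(\Psi)V_i=(v_i,\ s_i\circ\psi),\qquad
s_i(w)=\lambda^{-2}V_{i,2}\big(r(\lambda^2r^{-1}(w)),0\big),$$
where $V_{i,2}$ is the second component of $V_i$. Here $v_i$ is holomorphic near $\overline\Omega$, and $s_i$ is holomorphic on the neighbourhood $r(O)$ of $\psi(\overline\Omega)$. For small $t\in\R^k$ and $\varepsilon\in\R$ define
$$g_t=\psi+\sum t_iv_i,\qquad G_{t,\varepsilon}=\Big(g_t,\ \varepsilon x+\sum t_i\,s_i\circ g_t\Big).$$
Then $G_{0,0}=\Psi$, and $\partial_{t_i}G_{t,\varepsilon}=D\NN(\Psi)V_i$ at the origin. Since $D\Phi(\Psi)=\pi^u$, the implicit function theorem gives $t(\varepsilon)$, tending to $0$ with $\varepsilon$, such that $G_{t(\varepsilon),\varepsilon}\in W$.

For small $t$ we have $\partial_yg_t>0$ on the convex set $B_\rho$. So for $\varepsilon\neq0$ the map $(g_t,\varepsilon x)$ embeds $B_\rho$, with Jacobian $-\varepsilon\,\partial_yg_t$. The map $G_{t,\varepsilon}$ is its composition with the shear $(x,y)\mapsto(x,y+\sum t_is_i(x))$.
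\end{proof}

The next lemma is the localization announced in the introduction.

\begin{lemma}\label{local}
Let $G\in W$ embed $D$, and let $U$ be a neighbourhood of $K_G$ in $\Omega$. There is $C>0$ such that
$$|D\Phi(G)V|\leq C\sup_U|V|\qquad\text{for all }V\in H.$$
\end{lemma}

\begin{proof}
By (v), the identities (\ref{atoms}) hold on $\overline\Omega$. For $0\leq j<2^n$ the set $G^j(\Lambda^n\overline\Omega)$ therefore has diameter at most $\kappa^n\operatorname{diam}\Omega$, and it meets $K_G$. Fix $n\geq1$ such that all these sets lie in $U$.

The chain rule applied to $\NN^n(G)=\Lambda^{-n}G^{2^n}\Lambda^n$ expresses $D\NN^n(G)V$ as a sum of the maps $V\circ G^j\Lambda^n$, $0\leq j<2^n$, multiplied by bounded matrices independent of $V$. Hence $\|D\NN^n(G)V\|\leq C'\sup_U|V|$. Finally, (\ref{quot}) gives
\[D\Phi(G)=A(G_0)^{-1}\cdots A(G_{n-1})^{-1}\,D\Phi(G_n)\,D\NN^n(G).\qedhere\]
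\end{proof}

\subsection{The H\'enon-like model}

This subsection is needed only for Theorem \ref{measure}. The following statement combines Theorem 0.1 and Theorem A of \cite{Be2}, in the numbering of the arXiv version. The first of these is proved in \cite{Be1}.

\begin{theorem}[Berger]\label{berger}
Let $\eta>0$, and let $\mu_0>-2$ be close enough to $-2$. There is $\beta>0$ with the following property. Let
$$F_\mu(x,y)=(x^2+\mu+y,\,0)+B(x,y,\mu)$$
be a $C^2$ family of diffeomorphisms of $\R^2$. Assume that on $[-3,3]^2\times\R$ the $C^2$ norm of $B$ and $|\det DF_\mu|$ are less than $\beta$. Then, for all $\mu$ in a subset of $[-2,\mu_0]$ of relative measure greater than $1-\eta$, every ergodic $F_\mu$-invariant probability measure on $[-3,3]^2$ has a positive Lyapunov exponent.
\end{theorem}

\begin{lemma}\label{henon}
For every $\eta>0$ there are a compact interval $I$, a disk $D_*$ and $\varepsilon>0$ such that the following holds for either choice of sign. The maps
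$$F_\mu(x,y)=(x^2+\mu+y,\ \pm\varepsilon x),\qquad\mu\in I,$$
send $D_*$ into its interior. For every family $F'_\mu$ that is $C^2$-close to $F_\mu$ on $D_*\times I$, all periodic orbits of $F'_\mu$ in $D_*$ are saddles, except for a set of $\mu\in I$ of measure less than $\eta|I|$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{berger} with $\eta/2$, and write $\mu_0=-2+\theta$ with $0<\theta<1$. Put $I=[-2+\theta/2,\,-2+\theta]$ and $J=[-2+0.4\,\theta,\ 2-0.4\,\theta]$. For $\mu\in I$, the map $x^2+\mu$ sends $J$ into its interior. So for small $\delta$, and then small $\varepsilon$, all the $F_\mu$ send $J\times[-\delta,\delta]$ into a fixed smaller rectangle. Round the corners to obtain a convex disk $D_*$. We also take $\varepsilon$ much smaller than $\min(\beta,1)$.

The difference $F'_\mu-F_\mu$ extends from $D_*\times I$ to a compactly supported map on $\R^2\times\R$ of comparably small $C^2$ norm. If this norm is small enough, the extended $F'_\mu$ are diffeomorphisms satisfying the hypotheses of Theorem \ref{berger}, and they contract area on $D_*$. A periodic orbit in $D_*$ with a positive exponent is then a saddle.
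\end{proof}

\subsection{Gluing the models in a surface}

Let $M$ be a closed real analytic surface. In this subsection $D$ is any disk in $\R^2$.

\begin{definition}
A \emph{cell} of a diffeomorphism $f$ of $M$ is a triple $(\chi,q,\sigma)$, where $\chi$ is an analytic embedding of a neighbourhood of $D$ in $M$, $q\geq1$ and $\sigma=\pm1$, such that the disks $f^{\sigma j}(\chi D)$, $0\leq j<q$, are disjoint and $f^{\sigma q}(\chi D)\subset\Int\chi D$. The disk $\chi D$ is the \emph{base} of the cell, the union of the $q$ disks is its \emph{support}, and $\chi^{-1}f^{\sigma q}\chi:D\to D$ is its \emph{return map}.
\end{definition}

A cell of $f$ is also a cell of every nearby diffeomorphism.

Let $h$ be a $C^\infty$ diffeomorphism of $M$ with hyperbolic chain recurrent set. This set consists of finitely many sinks and sources and a compact hyperbolic set $\Gamma$ of saddle type. We say that $f_0$ is obtained from $h$ \emph{by surgery} if $f_0$ has finitely many cells with disjoint supports and there is a compact set $T$ such that:
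\begin{enumerate}
\item $T$ contains the sinks and sources of $h$ and is disjoint from $\Gamma$;
\item $f_0=h$ outside $T$;
\item every point of $T$ has an $f_0$-iterate in the interior of some base.
\end{enumerate}

\begin{lemma}\label{surgery}
To each sink or source of $h$, of period $q$, assign an analytic embedding $G$ of a neighbourhood of $D$ in $\R^2$ with $G(D)\subset\Int D$. Assume that $G$ preserves orientation if and only if $Dh^q$ does at that orbit. Then there are $C^\infty$ diffeomorphisms $f_0$, arbitrarily close to $h$ in the uniform topology, obtained from $h$ by surgery, with one cell for each sink or source. The return map of this cell is $G$, and $f_0^\sigma$ is analytic near its support.
\end{lemma}

\begin{proof}
We treat a sink, with $\sigma=1$; for a source apply the same construction to $h^{-1}$. Choose a small disk $\Delta$ around a point of the sink, such that $h^q(\Delta)\subset\Int\Delta$ and the disks $\Delta_j=h^j(\Delta)$, $0\leq j<q$, are disjoint. Let $D'$ be a slightly larger disk than $D$, with $G(D')\subset\Int D$. Choose analytic embeddings $\chi_j:D'\to\Int\Delta_j$, with $\chi_0(D')\subset\Int h^q(\Delta)$ and with $\chi_j$ oriented like $h^j\chi_0$.

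Two equally oriented embeddings of a disk in the interior of another disk differ by a diffeomorphism supported in that interior \cite[Chapter 8]{Hi}. So we can compose $h$ on the left with a diffeomorphism supported in the interiors of $\Delta_1,\dots,\Delta_{q-1},h^q(\Delta)$ and obtain $h_1$ satisfying, on $D'$,
$$h_1\chi_j=\chi_{j+1}\quad(j<q-1),\qquad h_1\chi_{q-1}=\chi_0G .$$
Let $\zeta$ be a diffeomorphism supported in $\Int\Delta$ that is the identity on $\chi_0G(D')$ and maps $h^q(\Delta)$ into $\Int\chi_0D$. Put $f_0=\zeta\circ h_1$.

Then $(\chi_0,q,1)$ is a cell with return map $G$. The map $f_0$ equals $h$ outside $h^{-1}(\bigcup\Delta_j)$, and every point of this set eventually enters $\Int\chi_0D$. If the disks $\Delta$ are small, the modifications at different orbits do not interfere, and $f_0$ is close to $h$.
\end{proof}

\begin{lemma}\label{outside}
Let $f_0$ be obtained from $h$ by surgery, and let $f$ be $C^1$-close to $f_0$. Then every periodic orbit of $f$ that meets no base is a saddle. If $\Gamma$ is finite, every ergodic measure of $f$ giving zero mass to the bases is carried by such an orbit. If $\Gamma$ is empty, there is no such measure.
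\end{lemma}

\begin{proof}
Let $f_n\to f_0$, and let $\nu_n$ be ergodic measures of $f_n$ giving zero mass to the bases. Any Hausdorff limit of their supports is compact, $f_0$-invariant and chain transitive, and it misses the interiors of the bases. So it misses $T$. It is therefore chain transitive for $h$ and contains no sink or source, so it lies in $\Gamma$.

Thus, for $f$ close to $f_0$, all the measures in question are supported in any prescribed neighbourhood of $\Gamma$. Near $\Gamma$ we have $f_0=h$, and the conclusions follow from the persistence of hyperbolicity.
\end{proof}

\section{Main result}

\begin{theorem}\label{sphere}
There is an orientation-preserving real analytic Kupka--Smale diffeomorphism of $S^2$ with neither sinks nor sources. It has zero topological entropy, exactly two periodic orbits of period $2^n$ for every $n\geq0$, and no other periodic orbit.
\end{theorem}

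We prove it together with the following general statement.

\begin{theorem}\label{general}
Let $h$ be a $C^\infty$ diffeomorphism of a closed real analytic surface, with hyperbolic chain recurrent set. Then $h$ is a uniform limit of real analytic Kupka--Smale diffeomorphisms with neither sinks nor sources. If $h$ is Morse--Smale, they can be chosen with zero topological entropy.
\end{theorem}

A homeomorphism of a closed surface is a uniform limit of diffeomorphisms \cite{Mu}. A diffeomorphism is a uniform limit of $C^\infty$ Axiom A diffeomorphisms with strong transversality \cite{Sh}, and these have hyperbolic chain recurrent set. So we obtain:

\begin{corollary}\label{dense}
Every homeomorphism of a closed real analytic surface is a uniform limit of real analytic Kupka--Smale diffeomorphisms with neither sinks nor sources.
\end{corollary}

\begin{theorem}\label{measure}
Let $M$ be a closed real analytic surface, for instance $S^2$, and let $\eta>0$. There is a non-empty open set $\mathcal F$ of $C^2$ families $(f_\mu)_{\mu\in[0,1]}$ of diffeomorphisms of $M$ such that:
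\begin{enumerate}
\item For every family in $\mathcal F$, the set of $\mu$ for which all periodic orbits of $f_\mu$ are saddles has measure greater than $1-\eta$.
\item For a dense set of families in $\mathcal F$, the map $(\mu,x)\mapsto f_\mu(x)$ is real analytic, and $f_\mu$ is Kupka--Smale with neither sinks nor sources for a set of $\mu$ of measure greater than $1-\eta$.
\end{enumerate}
\end{theorem}

\subsection{Approximation by polynomials}

We regard $M$ as an analytic submanifold of some $\R^d$ \cite{Gr}, and we denote by $\Pi$ the analytic retraction of a tubular neighbourhood onto $M$. A smooth map $Y:M\to\R^d$ is extended to $\R^d$ by cutting off $Y\circ\Pi$ away from $M$. If $Y$ is analytic near a compact set $K\subset M$, so is the extension. The following fact is classical; we include the proof because the convergence in the complex domain is essential.

\begin{lemma}\label{approx}
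Let $u:\R^d\to\R^d$ be $C^\infty$ with compact support, and analytic near a compact set $K$. Then $u$ extends holomorphically to a neighbourhood $U$ of $K$ in $\C^d$, and there are polynomial maps converging to $u$ uniformly on $U$, and uniformly with all derivatives on compact subsets of $\R^d$.
\end{lemma}

\begin{proof}
Write $w^2=\sum w_i^2$ for $w\in\C^d$. The maps
$$u_\tau(z)=(\tau/\pi)^{d/2}\int_{\R^d}u(y)\,e^{-\tau(z-y)^2}dy$$
are real and entire, and they converge to $u$ on $\R^d$ with all derivatives as $\tau\to\infty$.

Let $c\in K$, and let $u$ extend to a bounded holomorphic map on the complex ball of centre $c$ and radius $3R$. Let $\theta:\R^d\to[0,1]$ be smooth, equal to $1$ on $|y-c|\leq R$ and supported in $|y-c|<2R$. For $z=x+iv$ with $|z-c|<R/4$, Stokes' theorem allows us to move the domain of integration to $y\mapsto y+i\theta(y)v$. Over $|y-c|\leq R$ the integrand becomes $u(y+iv)e^{-\tau|x-y|^2}$, and this part converges uniformly to $u(z)$. Elsewhere
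$$\operatorname{Re}\big(z-y-i\theta(y)v\big)^2\geq|x-y|^2-|v|^2\geq R^2/2,$$
so the remaining part tends uniformly to $0$.

Cover $K$ by finitely many of the balls $|z-c|<R/4$, and replace each $u_\tau$ by a Taylor polynomial of high degree.
\end{proof}

Given a closed ball in $\C^d$ centred at $0$ and containing $M$ in its interior, let $E$ be the closure of the polynomial maps in the uniform norm on that ball. It is a separable real Banach space. If $u:M\to\R^d$ takes values in the domain of $\Pi$, we write
$$f_u=\Pi\circ u:M\to M .$$
For $P\in E$ the map $f_P$ is real analytic.

\subsection{Unfolding of tangencies}

A \emph{tangency} of a diffeomorphism $f$ is an orbit $(x_j)_{j\in\mathbb Z}$ along which the unstable manifold of a saddle meets the stable manifold of a saddle non-transversally. Such an orbit is not periodic, and $x_0$ is isolated in its closure. Choose non-zero covectors $\ell_j$ at $x_j$ that vanish on the common tangent line and satisfy $\ell_{j+1}\circ Df(x_j)=\ell_j$. Near a saddle, $Df$ expands the normal direction of the stable manifold and contracts that of the unstable manifold. So $|\ell_j|$ decays exponentially as $j\to\pm\infty$. For a continuous field $Y(x)\in T_{f(x)}M$ define the Melnikov sum
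$$m(Y)=\sum_{j\in\mathbb Z}\ell_{j+1}\big(Y(x_j)\big).$$
It is continuous in the uniform norm of $Y$.

Let $f_t$ be a smooth family with $f_0=f$ and velocity $Y$ at $t=0$. Let $y_t$ and $z_t$ be smooth curves of points on the continuations of the unstable and the stable manifold, with $y_0=z_0=x_0$. The velocities $w_j$ of $f_t^j(y_t)$ at $t=0$ are bounded for $j\leq0$, and they satisfy
$$\ell_{j+1}(w_{j+1})-\ell_j(w_j)=\ell_{j+1}(Y(x_j)).$$
The same holds for $z_t$ and $j\geq0$. Summing, we get
\begin{equation}\label{mel}
\ell_0(\dot y_0-\dot z_0)=m(Y).
\end{equation}

\begin{lemma}\label{bump}
Let $P\in E$ be such that $f_P$ is a diffeomorphism. Let $(x_j)$ be a tangency of $f_P$, and let $K\subset M$ be a compact set with $x_0\notin K$. There are polynomial maps $Z^{(n)}$ that tend to $0$ uniformly on a neighbourhood of $K$ in $\C^d$ and satisfy $m(\partial_{Z^{(n)}}f_P)\to1$.
\end{lemma}

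\begin{proof}
Here $\partial_Zf_P(x)=D\Pi(P(x))Z(x)$, and $D\Pi$ maps onto the tangent plane of $M$. Take a smooth $Z$ supported in a small ball around $x_0$ that misses $K$ and the other points $x_j$, with $\ell_1(D\Pi(P(x_0))Z(x_0))=1$. Apply Lemma \ref{approx} to $Z$.
\end{proof}

\begin{proposition}\label{sard}
Let $\OO$ be an open subset of a separable Banach space $E_0$, and let $(f_e)_{e\in\OO}$ be diffeomorphisms of $M$ such that $(e,x)\mapsto f_e(x)$ is $C^\infty$. Assume that for every $e$ and every tangency of $f_e$ there is $Z\in E_0$ with $m(\partial_Zf_e)\neq0$.

Then the set of $e$ for which $f_e$ has a tangency is Borel. For each $\delta>0$ there is a probability measure $\nu$ on the $\delta$-ball of $E_0$ such that, whenever the $\delta$-ball around $e$ lies in $\OO$, the map $f_{e+Z}$ has no tangency for $\nu$-almost every $Z$.
\end{proposition}

\begin{proof}
Near any parameter, the local invariant manifolds of a saddle have parametrizations $\gamma^u(e,s)$ and $\gamma^s(e,s')$, with $s,s'\in(-1,1)$, that are smooth in all variables. Since $E_0\times M$ has a countable base, countably many such parametrizations cover all saddles of all $f_e$. Every tangency is therefore detected by one of countably many equations
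\begin{equation}\label{meet}
f_e^n(\gamma^u(e,s))=\gamma^s(e,s'),
\end{equation}
at a solution where the derivatives in $s$ and $s'$ of the two sides are parallel. Restricting $s$ and $s'$ to compact intervals shows that the set of parameters with a tangency is Borel.

Choose vectors $Z_i\in E_0$ with dense span and $\sum\|Z_i\|<\delta$. Let $\nu$ be the law of $Z(\omega)=\sum\omega_iZ_i$, where $\omega$ is uniformly distributed in the compact cube $[-1,1]^{\mathbb N}$. Let $A_i$ be the set of $\omega$ such that $f_{e+Z(\omega)}$ has a tangency with $m(\partial_{Z_i}f)\neq0$. By the hypothesis and the density of the span, it suffices to show that each $A_i$ is null.

By (\ref{mel}), the condition $m(\partial_{Z_i}f)\neq0$ says that the difference of the $\omega_i$-derivatives of the two sides of (\ref{meet}) is not parallel to the common tangent line. For each equation, the corresponding triples $(\omega,s,s')$ thus form a locally closed set. Hence $A_i$ is $\sigma$-compact.

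Now fix all coordinates except $\omega_i$. Near such a triple, the solutions $(\omega_i,s,s')$ of (\ref{meet}) form a smooth curve, and the triple is a critical point of the function $\omega_i$ on this curve. By Sard's theorem the corresponding values of $\omega_i$ form a null set. Fubini's theorem concludes the proof.
\end{proof}

\subsection{Reduction to finitely many equations}\label{reduction}

Let $h$ be as in Theorem \ref{general}, and let $D$ again be the disk of subsection 2.1. By Lemmas \ref{embed} and \ref{surgery}, arbitrarily close to $h$ there is a $C^\infty$ diffeomorphism $f_0$ obtained by surgery, with cells $(\chi_i,q_i,\sigma_i)$, $1\leq i\leq L$, whose return maps $G^{(i)}$ are restrictions of elements of $W$. Let $K$ be the union of the $f_0$-orbits of the Cantor sets $\chi_i(K_{G^{(i)}})$. The map $f_0$ is analytic near $K$.

Let $u_0$ be the extension of $f_0$ to $\R^d$, and let $U$ be given by Lemma \ref{approx} for $u_0$ and $K$. We may take $U$ open, bounded and invariant under conjugation, with $u_0$ bounded on it. Let $X$ be the Banach space of maps $u:M\cup U\to\C^d$ that are $C^1$ and $\R^d$-valued on $M$, and bounded, holomorphic and real on $U$. Its norm is the sum of the $C^1$ norm on $M$ and the uniform norm on $U$. By Lemma \ref{approx},
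\begin{equation}\label{limit}
u_0\text{ is a limit in $X$ of polynomial maps.}
\end{equation}

For $u\in X$ close to $u_0$, the map $f_u$ is a diffeomorphism $C^1$-close to $f_0$. Let $M^{\C}\subset\C^d$ be a complexification of $M$. The retraction $\Pi$ extends holomorphically near $M$, with values in $M^{\C}$, and $f_0$ extends to a biholomorphism between two neighbourhoods of $K$ in $M^{\C}$. By the inverse function theorem, there is a neighbourhood $U_1$ of $K$ in $M^{\C}$ to which both $f_u$ and $f_u^{-1}$ extend holomorphically for all $u$ close to $u_0$. These extensions depend smoothly on $u$ in the uniform norm.

We have no control on the size of $U_1$, so we pass to a deep renormalization. For $G\in W$ embedding $D$, the sets $G^j(\Lambda^n\overline\Omega)$, $0\leq j\leq2^n$, lie within distance $O(\kappa^n)$ of $K_G$, by (\ref{atoms}) and (v). Put
$$\hat\chi_i=\chi_i\circ\Lambda^n,\qquad \hat q_i=2^nq_i .$$
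We fix $n$ so large that, for every $i$, the map $\hat\chi_i$ is holomorphic near $\overline\Omega$, the sets $f_0^{\sigma_ij}(\hat\chi_i\overline\Omega)$, $0\leq j\leq\hat q_i$, lie in $U_1$, and the last of them lies in the domain of the holomorphic extension of $\chi_i^{-1}$. Then
$$R_i(u)=\hat\chi_i^{-1}\circ f_u^{\sigma_i\hat q_i}\circ\hat\chi_i\ \in H$$
is defined and $C^\infty$ on a neighbourhood of $u_0$ in $X$, and $R_i(u_0)=\NN^n(G^{(i)})\in W$. The chain rule gives
\begin{equation}\label{DR}
\big(DR_i(u)Z\big)(z)=\sum_{j=0}^{\hat q_i}M_{i,j}(u,z)\,Z\big(f_u^{\sigma_ij}\hat\chi_i(z)\big),
\end{equation}
where the matrices $M_{i,j}$ are holomorphic in $z$ near $\overline\Omega$ and do not depend on $Z$.

Our equations are $\Theta(u)=0$, where
$$\Theta(u)=\big(\Phi(R_1(u)),\dots,\Phi(R_L(u))\big)\in(E^u)^L .$$
The target is finite dimensional, and $\Theta(u_0)=0$.

\begin{lemma}\label{zero}
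Let $u\in X$ be close to $u_0$, with $\Theta(u)=0$.
\begin{enumerate}
\item The return maps of the cells $(\chi_i,q_i,\sigma_i)$ of $f_u$ are doubling maps, and all periodic orbits of $f_u$ are saddles. If $h$ is Morse--Smale, $f_u$ has zero entropy.
\item There is a compact $f_u$-invariant set $K_u$ without periodic points with the following property. For every neighbourhood $U'$ of $K_u$ in $\C^d$ there is $C>0$ such that $|D\Theta(u)Z|\leq C\sup_{U'}|Z|$ for all polynomial maps $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The return map $G$ of the $i$-th cell is an embedding $C^1$-close to $G^{(i)}$. So $\NN^j(G)\in\VV$ for the finitely many $j<n$. The same holds for $j\geq n$, because $\NN^n(G)$ is the restriction of $R_i(u)\in W$. Thus $G$ is a doubling map.

An ergodic measure giving positive mass to a base is carried by the support of the cell, and it induces an ergodic measure of the return map. So Lemmas \ref{cascade} and \ref{outside} show that all periodic orbits are saddles. If $h$ is Morse--Smale, they also show that every ergodic measure is carried by a periodic orbit or an adding machine. The variational principle then gives zero entropy.

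Let $K_u$ be the union of the orbits of the sets $\hat\chi_i(K_{R_i(u)})$. It is compact, invariant and contains no periodic point. If $z$ lies in a small complex neighbourhood of $K_{R_i(u)}$, all the points at which $Z$ is evaluated in (\ref{DR}) belong to $U'$. So (2) follows from Lemma \ref{local}.
\end{proof}

\begin{lemma}\label{onto}
The differential $D\Theta(u_0)$ maps the space of polynomial maps onto $(E^u)^L$.
\end{lemma}

\begin{proof}
Fix $i$ and $V\in H$, and write $G=R_i(u_0)$. The map $G^{-1}$ is analytic near $K_G$. Take a $C^\infty$ vector field on $M$, supported in $\Int\hat\chi_iD$, that equals $(\hat\chi_i)_*(V\circ G^{-1})$ near $\hat\chi_i(K_G)$. Let $\zeta_t$ be its flow, and define $g_t$ by
$$g_t^{\sigma_i}=\zeta_t\circ f_0^{\sigma_i}.$$
The disks $f_0^{\sigma_ij}(\hat\chi_iD)$, $0\leq j<\hat q_i$, are disjoint. So the derivative of $\hat\chi_i^{-1}g_t^{\sigma_i\hat q_i}\hat\chi_i$ at $t=0$ equals $V$ at the real points near $K_G$. The return maps of the other cells do not change.

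The velocity $Y$ of $g_t$ at $t=0$ is smooth on $M$ and analytic near $K$. By Lemma \ref{approx} there are polynomial maps $Z^{(k)}$ converging to $Y$ on a complex neighbourhood of $K$. With $u=u_0$ and $Z=Y$, the right side of (\ref{DR}) is holomorphic near $K_G$, and at real points it is the derivative just computed. Hence it equals $V$ on a complex neighbourhood of $K_G$, and $DR_i(u_0)Z^{(k)}\to V$ uniformly on such a neighbourhood. In the same way, for $i'\neq i$ we get $DR_{i'}(u_0)Z^{(k)}\to0$ uniformly near $K_{R_{i'}(u_0)}$. Lemma \ref{local} now gives
$$D\Theta(u_0)Z^{(k)}\longrightarrow(0,\dots,0,D\Phi(G)V,0,\dots,0).$$
The map $D\Phi(G)$ is onto $E^u$. The image of the polynomials is a linear subspace of a finite dimensional space, so it is closed. It is therefore the whole space.
\end{proof}

\subsection{Proof of Theorems \ref{sphere} and \ref{general}}

We keep the notation of subsection \ref{reduction}. We define $E$ using a ball that contains $M\cup\overline U$ in its interior, so that restriction is a bounded linear map $E\to X$.

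\smallskip
\noindent\emph{An analytic map with only saddles.} By Lemma \ref{onto} there are polynomial maps $Z_1,\dots,Z_l$ such that the vectors $D\Theta(u_0)Z_j$ form a basis of $(E^u)^L$. The vectors $D\Theta(u)Z_j$ still form a basis for $u$ near $u_0$. The implicit function theorem gives continuous functions $t_j(u)$, vanishing at $u_0$, with
$$\Theta\Big(u+\sum t_j(u)Z_j\Big)=0$$
for all $u\in X$ near $u_0$. By (\ref{limit}) we may take $u$ polynomial. We obtain a polynomial map $P_0$, as close to $u_0$ in $X$ as we wish, with $\Theta(P_0)=0$.

Near $P_0$, the set $\Sigma=\{P\in E:\Theta(P)=0\}$ is a $C^\infty$ submanifold of $E$ of codimension $l$. From now on $\Sigma$ denotes a small piece of it around $P_0$, parametrized by an open ball in the separable space $E_0=T_{P_0}\Sigma$. By Lemma \ref{zero}, for every $P\in\Sigma$ the map $f_P$ is a real analytic diffeomorphism all of whose periodic orbits are saddles.

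\smallskip
\noindent\emph{Transversality.} Let $P\in\Sigma$, and let $(x_j)$ be a tangency of $f_P$. This orbit accumulates on a periodic orbit, while $K_P$ is compact, invariant and has no periodic point. So $x_0\notin K_P$. Let $Z^{(n)}$ be the polynomial maps given by Lemma \ref{bump} for the set $K_P$. By Lemma \ref{zero}(2), $D\Theta(P)Z^{(n)}\to0$. Hence there are numbers $t_j^{(n)}\to0$ such that
$$\tilde Z^{(n)}=Z^{(n)}+\sum t_j^{(n)}Z_j\ \in\ \ker D\Theta(P)=T_P\Sigma .$$
We still have $m(\partial_{\tilde Z^{(n)}}f_P)\to1$. So the family $(f_P)_{P\in\Sigma}$ satisfies the hypothesis of Proposition \ref{sard}. It follows that $f_P$ has no tangency for a dense set of $P\in\Sigma$.

For such $P$, the map $f_P$ is a real analytic Kupka--Smale diffeomorphism with neither sinks nor sources. It is as close to $h$ as we wish, and it has zero entropy if $h$ is Morse--Smale. This proves Theorem \ref{general}.

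For Theorem \ref{sphere}, let $h$ be the north--south map of $S^2$. Then $\Gamma$ is empty, and there are two cells, both with $q=1$. Lemmas \ref{cascade} and \ref{outside} give the list of periodic orbits. \qed

\begin{remark}
On the round sphere $\Pi(x)=x/|x|$. So the map $f_{P_0}=P_0/|P_0|$ is an algebraic diffeomorphism of $S^2$ all of whose periodic orbits are saddles. The transversality step uses polynomials of unbounded degree, and we do not know whether an algebraic example can be Kupka--Smale.
\end{remark}

\subsection{Proof of Theorem \ref{measure}}

Let $h$ be a Morse--Smale diffeomorphism of $M$, and let $L$ be its total number of sinks and sources. Apply Lemma \ref{henon} with $\eta/L$ to get $I$, $D_*$ and the two families $F_\mu$. Fix $\mu_*\in I$. Lemma \ref{surgery}, with the disk $D_*$, gives a diffeomorphism $f$ obtained from $h$ by surgery whose return maps are $F_{\mu_*}$, with the appropriate signs.

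For each cell $(\chi,q,\sigma)$, the isotopy extension theorem gives a smooth family of diffeomorphisms $\zeta_\mu$, supported in $\Int\chi D_*$, with $\zeta_\mu\chi F_{\mu_*}=\chi F_\mu$ on $D_*$. Replace $f^\sigma$ by $\zeta_\mu\circ f^\sigma$, for each cell in turn. We get a smooth family $(f_\mu)_{\mu\in I}$. Each $f_\mu$ is obtained from $h$ by surgery, with the same cells, and its return maps are $F_\mu$.

Let $\mathcal F$ be a small $C^2$ neighbourhood of this family, and consider any family in $\mathcal F$. By Lemma \ref{outside} and the compactness of $I$, for every $\mu$ the periodic orbits that meet no base are saddles. By Lemma \ref{henon}, those that meet a given base are saddles, except for a set of $\mu$ of measure less than $\eta|I|/L$. After rescaling $I$ to $[0,1]$, this proves (1).

By the Weierstrass theorem, any family in $\mathcal F$ is $C^2$-approximated by families $(f_{P_\mu})$, where $P_\mu(x)$ is polynomial in $(\mu,x)$. Let $\OO$ be the open set of $P\in E$ for which $f_P$ is a diffeomorphism. By Lemma \ref{bump}, with $K=\emptyset$, the family $(f_P)_{P\in\OO}$ satisfies the hypothesis of Proposition \ref{sard}. Take $\delta$ arbitrarily small, so that $(f_{P_\mu+Z})_\mu\in\mathcal F$ whenever $\|Z\|<\delta$, and let $\nu$ be the corresponding measure.

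For each $\mu$, the map $f_{P_\mu+Z}$ has no tangency for $\nu$-almost every $Z$. By Fubini's theorem, for $\nu$-almost every $Z$ it has no tangency for almost every $\mu$. The family $(f_{P_\mu+Z})_\mu$ is real analytic, and together with (1) this proves (2). \qed

\begin{remark}
Sinks and sources persist under perturbation. So if statement (1) held with full measure, there would be a $C^2$-open set of diffeomorphisms with neither sinks nor sources. We do not decide whether such an open set exists on $S^2$.
\end{remark}

\end{document}
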